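\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tf}{\tilde f}
\newcommand{\tg}{\tilde g}
\newcommand{\bw}{\bar w}

\begin{document}

\title[Well-posedness of the radial Landau--Coulomb equation]
{Well-posedness of the spatially homogeneous Landau equation
with Coulomb potential for radial solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a stability inequality between any two radially symmetric weak
solutions of the spatially homogeneous Landau equation with Coulomb potential.
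It shows that every radial probability measure with finite energy generates
exactly one radial weak solution, which is global and depends H\"older
continuously on its initial value. Earlier uniqueness theorems need at least
the scaling-critical regularity of $L^{3/2}$. The present one covers all radial
data with finite mass, energy and entropy, and singular measures as well.
The proof rests on a metric, weighted by the diffusion coefficient of the
solution, in which the flow is a contraction. Uniqueness without symmetry
remains open.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The Landau equation}

The distribution $f_t(v)$ of the velocities $v\in\R^3$ in a homogeneous plasma
is modelled by
\begin{equation}\label{eq:L}
\partial_t f_t(v)=\frac38\,\mathrm{div}\int_{\R^3}a(v-v_*)
\big[f_t(v_*)\nabla f_t(v)-f_t(v)\nabla f_t(v_*)\big]dv_*,
\end{equation}
where $a(z)=|z|^{\gamma}(|z|^2I-z\otimes z)$. Throughout the paper
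$\gamma=-3$, which is the Coulomb case, and we put
$b(z)=\mathrm{div}\,a(z)=-2z/|z|^3$. The factor $3/8$ only fixes the unit of
time. For smooth solutions, \eqref{eq:L} is equivalent to
\begin{equation}\label{eq:nondiv}
\partial_t f=\tfrac38\,(a*f):\nabla^2f+3\pi f^2 .
\end{equation}
Such solutions conserve mass, momentum and energy, and their entropy
$\int f\log f$ decreases. If $f$ is a solution, so is
$\lambda^2f_{\lambda^2t}(\lambda v)$. This change of scale preserves the size of
the diffusion matrix $a*f$ and the $L^{3/2}$ norm, so $L^{3/2}$ is the critical
space. Mass, energy and entropy are far from controlling it.

\subsection{Existing results and goals}

Villani \cite{V} built global weak solutions, called $H$-solutions, for all data
with finite mass, energy and entropy. Fournier and Gu\'erin \cite{FG} proved
uniqueness under these physical assumptions alone when $1-\sqrt5<\gamma<0$.
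For $\gamma\in(-3,-2]$ their result is local in time and needs an $L^p$ bound.
They singled out the Coulomb case as the most interesting one. There,
Fournier \cite{F} proved uniqueness in $L^1([0,T],L^\infty)$.

Guillen and Silvestre \cite{GS} have since shown that smooth solutions do not
blow up, and solutions with rough data are known to be regularized, see
\cite{DGGL,Ji,Xu}. What is missing is uniqueness at the initial time. It is
known, in suitable classes of solutions and with moment conditions, in $L^p$
with $p>3/2$ \cite{CG}, in $L^{3/2}$ \cite{GGL,GSun}, and in a logarithmic
variant of the critical space $H^{-1/2}$ \cite{HJL}. Tabary \cite{T} proved a
weak-strong principle. None of these results applies to a datum such as
$|v|^{-\beta}\mathbf 1_{\{|v|\le1\}}$ with $2<\beta<3$, although its mass,
energy and entropy are finite.

We settle the question for radial solutions, that is, for solutions invariant
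under rotations. They form the classical model of an isotropic plasma
\cite{MRC} and were studied in \cite{BGP,BC,GG}. We will prove that,
in this class:

\smallskip
(a) existence and uniqueness hold for every initial probability measure with
finite energy, with no integrability or entropy condition on the solutions;

(b) the solution is a H\"older continuous function of the datum, with constants
that do not depend on any regularity;

(c) this stability is uniform in time for data with the same energy and a
moment of order $6$.
\smallskip

To our knowledge, this is the first uniqueness theorem for \eqref{eq:L} that
covers singularities of arbitrary strength. It concerns the true Landau
operator, not the Krieger--Strain model \cite{KS}, which is often called the
isotropic Landau equation.

The symmetry is used in an essential way. We do not prove uniqueness for general
data of finite entropy, and we do not exclude that a rough radial datum also
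generates non-radial solutions.

\subsection{Some notation}

We write $m_k(f)=\int|v|^kf(dv)$, $\langle v\rangle=(1+|v|^2)^{1/2}$,
$x\wedge y=\min(x,y)$ and $x\vee y=\max(x,y)$. The Wasserstein distances are
denoted by $\cW_1$ and $\cW_2$. For a radial measure $f$ and $x>0$, we set
\begin{equation}\label{def:WD}
W[f](x)=\int(x-|v|^2)_+\,f(dv),\qquad
D[f](x)=\int\Big(\frac{|v|^2}{x^{3/2}}\wedge\frac1{|v|}\Big)f(dv).
\end{equation}
The second derivative of $W[f]$ is the image of $f$ under $v\mapsto|v|^2$, so
$W[f]$ determines $f$. We shall see that $\frac23D[f](x)$ is the radial
eigenvalue of $a*f$ on the sphere $|v|^2=x$.

If $f\ge0$ has mass at most $1$, then $D[f]$ is nonincreasing, $x^{3/2}D[f]$ is
nondecreasing, and
\begin{equation}\label{eq:Dbounds}
(1\wedge x^{-3/2})\,D[f](1)\le D[f](x)\le x^{-1/2}\wedge\big(m_2(f)\,x^{-3/2}\big).
\end{equation}
Among probability measures, $D[f](1)$ vanishes only for $f=\delta_0$.

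Finally, fix a smooth nonincreasing function $\chi$ on $(0,\infty)$, equal to $1$
on $(0,1]$ and to $x^{-6}$ on $[2,\infty)$. Set $\chi_L(x)=\chi(x/L)$ for
$L\ge1$, and $\chi_\infty=1$.

\subsection{Weak solutions}

For a test function $\varphi$, let $\cL\varphi(v,v)=0$ and, with $z=v-v_*\neq0$,
\[
\cL\varphi(v,v_*)=\tfrac3{16}\,a(z):\big(\nabla^2\varphi(v)+\nabla^2\varphi(v_*)\big)
+\tfrac38\,b(z)\cdot\big(\nabla\varphi(v)-\nabla\varphi(v_*)\big).
\]
If $\varphi(v)=\psi(|v|^2)$, $x=|v|^2$ and $y=|v_*|^2$, a direct computation gives
\begin{equation}\label{eq:Lrad}
\cL\varphi(v,v_*)=\frac{3}{4|z|^3}\Big[\big(\psi''(x)+\psi''(y)\big)|v\times v_*|^2
-\big(\psi'(x)-\psi'(y)\big)(x-y)\Big].
\end{equation}
Hence $|\cL\varphi|\le C\|\psi''\|_\infty(|v|+|v_*|)^2/|z|$. The mean of $1/|z|$
over the directions of $v$ and $v_*$ is $1/(|v|\vee|v_*|)$. So $\cL\varphi$ is
integrable against $f\otimes f$ for every radial $f$ with finite mass and energy.

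\begin{defi}\label{def:weak}
A radial weak solution on $[0,T]$ is a weakly continuous family
$(f_t)_{t\in[0,T]}$ of radial probability measures, with
$\sup_tm_2(f_t)<\infty$, such that
\[
\int\varphi\,df_t=\int\varphi\,df_0+\int_0^t\iint\cL\varphi(v,v_*)\,f_s(dv)f_s(dv_*)\,ds
\]
for all $t\in[0,T]$ and all $\varphi(v)=\psi(|v|^2)$ with
$\psi\in C_c^\infty([0,\infty))$.
\end{defi}

By a theorem of Desvillettes \cite{D}, $H$-solutions satisfy this weak
formulation. The definition thus includes all radial $H$-solutions of mass one.

\subsection{A general inequality}

Here is the main result.

\begin{thm}\label{thm:main}
Let $T,A,\kappa>0$. There is a constant $C=C(T,A,\kappa)$ with the following
property. Let $f$ and $\tf$ be radial weak solutions on $[0,T]$ such that
\begin{equation}\label{hyp}
m_2(f_0)\vee m_2(\tf_0)\le A,\qquad D[f_0](1)\wedge D[\tf_0](1)\ge\kappa .
\end{equation}
Then for all $t\in[0,T]$ and all $L\in[1,\infty]$,
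\[
\int_0^\infty\big(W[f_t]-W[\tf_t]\big)^2\chi_L\sqrt x\,dx
\le e^{CL^{-3/2}}\int_0^\infty
\Big(\frac{W[f_0]-W[\tf_0]}{D[f_0]\wedge D[\tf_0]}\Big)^2\chi_L\frac{dx}{\sqrt x}.
\]
\end{thm}

For $L<\infty$ the right-hand side is always finite. For $L=\infty$ the constant
is $1$, whatever the time.

In contrast with \cite{FG,F}, there is no exponential of a norm of the
solutions. The reason is that, for a small perturbation $w$ of $W[f]$, the
quantity
\begin{equation}\label{eq:metric}
\int_0^\infty\Big(\frac{w(x)}{D[f](x)}\Big)^2\frac{dx}{\sqrt x}
\end{equation}
does not increase along the linearized flow. It plays for radial Coulomb
solutions the role that $\cW_2$ plays for Maxwell molecules in the work of
Tanaka \cite{Ta}.

The weight can be understood heuristically. Particles fall towards a dense and
cold cluster, and this stretches radial perturbations at an arbitrarily high
rate. But they also heat the cluster, so that $D$ grows at a comparable rate.
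Dividing by $D$ compensates for the stretching.

The one-dimensional form of the radial equation is classical \cite{MRC,BGP}, and
its integrated version was used for a priori bounds in \cite{GG}. Deducing a
contraction from an infinitesimal estimate along paths is a standard device,
see \cite{OW}. We identify weak solutions through the error formula for
Lipschitz semigroups, as Bressan \cite{B} does for conservation laws. The new
ingredients are the metric \eqref{eq:metric} and its monotonicity.

\subsection{Applications}

\begin{cor}\label{cor:wp}
(i) Let $f_0$ be a radial probability measure with $m_2(f_0)<\infty$. There is a
radial weak solution on $[0,\infty)$ starting from $f_0$. It is unique on each
interval $[0,T]$, and it conserves the energy.

(ii) If two radial weak solutions satisfy \eqref{hyp}, then
\[
\sup_{t\in[0,T]}\cW_1(f_t,\tf_t)\le C(T,A,\kappa)\,\cW_2(f_0,\tf_0)^{1/9}.
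\]

(iii) If in addition $m_2(f_0)=m_2(\tf_0)$ and $m_6(f_0)\vee m_6(\tf_0)\le A$, then
\[
\sup_{t\ge0}\cW_1(f_t,\tf_t)\le C(A,\kappa)\,\cW_2(f_0,\tf_0)^{1/72}.
\]
\end{cor}

We have not tried to optimize the exponents. By (i), a relatively compact family
of radial approximations, whose limit points are weak solutions with datum
$f_0$, converges without extraction of a subsequence. This applies for instance
to the grazing collisions limit of \cite{V} for radial solutions of the
Boltzmann equation.

\subsection{Plan of the paper}

Section \ref{sec:ineq} contains the proof of Theorem \ref{thm:main}, whose
central computation is Proposition \ref{prop:key}. Corollary \ref{cor:wp} is
derived in Section \ref{sec:appli}.

\section{A general inequality}\label{sec:ineq}

\subsection{The equation in the energy variable}

Let $f$ be a radial, possibly signed, measure and let $\mu$ be its image under
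$v\mapsto|v|^2$. Besides $W$ and $D$, we use the following linear functions
of $f$:
\[
M=\mu([0,x]),\quad P=\frac{M}{\sqrt x},\quad
E=\frac1{x^{3/2}}\int_{[0,x]}y\,\mu(dy),\quad
U=\int_{(x,\infty)}\frac{\mu(dy)}{\sqrt y}.
\]
Thus $D=U+E$, and $0\le E\le P$ when $f\ge0$. If $f$ is a continuous function,
we also set $K=\sqrt x\,W''$, which equals $2\pi x f(v)$ on $|v|^2=x$. With
$\Theta=x\frac{d}{dx}$, we then have
\begin{equation}\label{eq:der}
\Theta U=-K,\qquad \Theta P=K-\tfrac12P,\qquad \Theta D=-\tfrac32E .
\end{equation}
For a function $w$ with at most linear growth, let
\[
\bw(x)=\tfrac32x^{3/2}\int_x^\infty w(y)y^{-5/2}dy,\qquad\text{so that}\qquad
\Theta\bw=\tfrac32(\bw-w).
\]
All these quantities can be recovered from $W$:
\begin{equation}\label{eq:fromW}
\begin{aligned}
x^{3/2}P&=\Theta W,& x^{3/2}K&=\Theta^2W-\Theta W,\\
x^{3/2}D&=\tfrac12(\overline W-3W),&\qquad
x^{3/2}U&=\tfrac12(\overline W-W)-\Theta W .
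\end{aligned}
\end{equation}
The first line is immediate. By linearity, it suffices to check the second one
for $\mu=\delta_y$. In that case $\overline W=2x^{3/2}y^{-1/2}$ for $x<y$ and
$\overline W=3x-y$ for $x>y$.

\begin{lem}\label{lem:radial}
Let $f\ge0$ be radial, with mass at most $1$ and finite energy. Define the
signed measure
\[
Q[f](dx)=xD(x)\,\mu(dx)-\tfrac32M(x)U(x)\,dx
\]
on $[0,\infty)$, with $xD(x)=0$ at $x=0$.

(i) The total variation of $Q[f]$ is at most $\frac52m_1(f)$.

(ii) For $\varphi$ as in Definition \ref{def:weak},
$\iint\cL\varphi\,df\,df=\int\psi''\,dQ[f]$. This number is the integral against
$\mu\otimes\mu$ of a bounded continuous function depending only on $\psi$.

(iii) We have $a*f\ge\frac23D[f](|v|^2)\,I$ for $v\ne0$.

(iv) Radial weak solutions conserve the energy.
\end{lem}

\begin{proof}
Point (i) follows from $xD\le\sqrt x$, $M\le1$ and $\int_0^\infty U\,dx=m_1(f)$.

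For $|v|^2=x<y=|v_*|^2$, the means over directions of $|z|^{-3}$ and of
$|v\times v_*|^2|z|^{-3}$ are $y^{-1/2}/(y-x)$ and $\frac23xy^{-1/2}$. The second
formula also holds for $x=y>0$. By \eqref{eq:Lrad}, the mean of $\cL\varphi$ for
$x\le y$ is
\[
\frac1{2\sqrt y}\Big[x\big(\psi''(x)+\psi''(y)\big)-\frac32\int_x^y\psi''\Big].
\]
Extended by symmetry, and by $0$ at the origin, this function is bounded and
continuous. Integrating it against $\mu\otimes\mu$ gives (ii).

Since $a(z):v\otimes v=|v\times v_*|^2|z|^{-3}$, the radial eigenvalue of $a*f$
is $\frac23D$. The other two eigenvalues are equal, and the trace is
$2(P+U)\ge2D$. This proves (iii).

For (iv), use the test function $R\psi(x/R)$, where $\psi(x)=x$ on $[0,1]$. Its
second derivative is $O(1/R)$. We conclude from (i) and (ii) as $R\to\infty$.
\end{proof}

\subsection{Regular solutions}

Let $\cC$ be the set of nonzero, nonnegative, continuous radial functions of mass
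at most $1$ that are bounded by some Maxwellian. We say that $g^n\to g$ in $\cC$
if the convergence is uniform and
$\sup_n\|\langle v\rangle^6g^n\|_\infty<\infty$.

We use two known results.
\begin{itemize}
\item For $g\in\cC$, equation \eqref{eq:L} has a global solution $S_tg$ starting
from $g$. It is smooth for $t>0$, continuous up to $t=0$, and bounded by a
Maxwellian on each interval $[0,T]$. This is \cite[Theorem 1.2]{GS}; see
\cite{HST} for the behaviour at $t=0$.
\item There is at most one weak solution with a given initial value among those
that have bounded energy and belong to $L^1([0,T],L^\infty)$ \cite{F}.
\end{itemize}
In particular $S_tg$ is radial, and $(S_t)_{t\ge0}$ is a semigroup on $\cC$.

\begin{lem}\label{lem:reg}
Let $g\in\cC$ and $T>0$.

(i) Along $S_tg$, we have $\partial_tW=Q=\sqrt x\,(DK-\frac32PU)$ and
\begin{equation}\label{eq:Dt}
x\,\partial_tD=-\tfrac32DK+\tfrac32PU+\tfrac34\,x\int_x^\infty K(E+P)\frac{dy}{y^2}.
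\end{equation}

(ii) For all $t\ge0$, $D[S_tg](1)\ge\frac13e^{-5t}D[g](1)$.

(iii) If $\|\langle v\rangle^6g\|_\infty+\|\nabla^2g\|_\infty\le B$, then
$\|\langle v\rangle^6S_tg\|_\infty\le C_B$ and $\|S_tg-g\|_\infty\le C_Bt$ for
$t\le1/(6\pi B)$.

(iv) If $g^n\to g$ in $\cC$, then $\int_0^T\|S_tg^n-S_tg\|_\infty dt\to0$.
\end{lem}

\begin{proof}
The equation for $W$ is Lemma \ref{lem:radial}-(ii). By \eqref{eq:fromW},
\[
\partial_tD=\tfrac34\int_x^\infty\big(DK-\tfrac32PU\big)\frac{dy}{y^2}
-\frac3{2x}\big(DK-\tfrac32PU\big).
\]
By \eqref{eq:der}, $(DK-\frac32PU)y^{-2}=(PU/y)'+K(E+P)y^{-2}$. This yields
\eqref{eq:Dt}.

In particular $\partial_tD\ge-\frac32DK/x$. Since $\int_1^2K\,dx/x\le1$ and
$D(1)\le2^{3/2}D(2)$,
\[
\frac d{dt}\int_1^2D\,dx\ge-\tfrac32D(1)\ge-5\int_1^2D\,dx .
\]
As $2^{-3/2}D(1)\le\int_1^2D\,dx\le D(1)$, point (ii) follows.

Suppose now that $\|g\|_\infty\le B$. By the maximum principle for
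\eqref{eq:nondiv}, $\|S_tg\|_\infty\le2B$ for $t\le t_B=1/(6\pi B)$. On this
interval $|a*S_tg|\le C(1+B)$. Comparison with
$e^{\lambda t}\langle v\rangle^{-6}$, for $\lambda$ large, gives
\begin{equation}\label{eq:tail}
\|\langle v\rangle^6S_tg\|_\infty\le C_B\|\langle v\rangle^6g\|_\infty,\qquad t\le t_B.
\end{equation}
Under the assumption of (iii), $u=S_tg-g$ vanishes at $t=0$ and satisfies
$|\partial_tu-\frac38(a*S_tg):\nabla^2u|\le C_B$. Hence $|u|\le C_Bt$.

For (iv), take $B=1+\sup_{t\le T}\|S_tg\|_\infty$. For large $n$, the functions
$S_tg^n$ satisfy \eqref{eq:tail} on $[0,t_B]$. By (ii), \eqref{eq:Dbounds} and
Lemma \ref{lem:radial}-(iii), the matrices $a*S_tg^n$ are bounded and locally
elliptic, uniformly in $n$. The Krylov--Safonov H\"older estimate \cite{KSa}
shows that $S_tg^n$ is locally equicontinuous on $(0,t_B]\times\R^3$. Any limit
point is a bounded weak solution starting from $g$, hence equals $S_tg$. By
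\eqref{eq:tail}, $S_tg^n\to S_tg$ in $\cC$ for each $t\in(0,t_B]$. We repeat the
argument from time $t_B$, finitely many times, and conclude by dominated
convergence.
\end{proof}

\subsection{The contraction}

For $1\le L<\infty$ we use the norms
\[
\|w\|_L^2=\int_0^\infty w^2\chi_L\sqrt x\,dx,\qquad
\|w\|_{f,L}^2=\int_0^\infty\frac{w^2}{D[f]^2}\,\chi_L\frac{dx}{\sqrt x}.
\]
By \eqref{eq:Dbounds}, $\|w\|_L\le\|w\|_{f,L}$. Both norms are finite if
$|w|\le C(1+x)$ and $D[f](1)>0$.

\begin{prop}\label{prop:key}
Let $g_0,\tg_0\in\cC$ satisfy \eqref{hyp}, and put $g_t=S_tg_0$,
$\tg_t=S_t\tg_0$ and
\[
\cE(t)=\big\|W[g_t]-W[\tg_t]\big\|^2_{(g_t+\tg_t)/2,\,L}.
\]
There are an absolute constant $C_0$ and a constant $C=C(T,A,\kappa)$ such that
for all $1\le L<\infty$ and $t\le T$,
\[
\cE'(t)\le\big(C_0\|g_t-\tg_t\|_\infty+CL^{-3/2}\big)\,\cE(t).
\]
\end{prop}

The first term involves only the difference of the two solutions. It will
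disappear when they are infinitesimally close.

\begin{proof}
Let $h=g_t-\tg_t$, $w=W[h]$ and $u=\Theta w$. The letters $D,U,E,P,K$ without
argument refer to the mean $(g_t+\tg_t)/2$. We set
\[
\eta=E/D,\qquad\zeta=P/D,\qquad\xi=K/D,\qquad\omega=x^{-1/2}/D .
\]
Then $U/D=1-\eta$ and
\begin{equation}\label{eq:cone}
0\le\eta\le1,\qquad\zeta\ge\eta,\qquad\xi\ge0 .
\end{equation}

\smallskip
{\it Step 1.} We first differentiate $\cE$. Since $Q$ is quadratic,
\[
\partial_tw=\sqrt x\,\big(DK[h]+KD[h]-\tfrac32UP[h]-\tfrac32PU[h]\big).
\]
By \eqref{eq:fromW}, this reads
\[
\frac{x\,\partial_tw}{D}=\Theta u-u+\frac\xi2(\bw-3w)-\frac32(1-\eta)u
+\frac32\zeta\Big(u+\frac{w-\bw}2\Big).
\]
The right-hand side of \eqref{eq:Dt} is also quadratic. So $x\partial_tD$ equals
its value at the mean, plus one quarter of its value at $h$. We have
\[
|K[h]|+|P[h]|+|E[h]|\le C_0x\|h\|_\infty,\qquad
|D[h]|\vee|U[h]|\le2D,\qquad |K[h]|\le2K,
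\]
and $\int_x^\infty K\,dy/y=U\le D$. The value at $h$ is therefore at most
$C_0xD\|h\|_\infty$ in modulus. For the mean, the integral in \eqref{eq:Dt} is
nonnegative. Hence
\[
\frac{x\,\partial_tD}{D^2}\ge-\frac32\xi+\frac32\zeta(1-\eta)-C_0\frac xD\|h\|_\infty .
\]
Combining the two formulas, and changing $C_0$, we obtain
\begin{equation}\label{eq:step1}
\cE'\le\int_0^\infty\omega\chi_L\,J\,\frac{dx}x+C_0\|h\|_\infty\cE,
\end{equation}
where
\[
J=2w\Theta u+(3\eta+3\zeta-5)wu+\xi w\bw+\tfrac32\zeta w(w-\bw)-3\zeta(1-\eta)w^2 .
\]

\smallskip
{\it Step 2.} We show that $\omega J$ is bounded above by an exact derivative.
By \eqref{eq:der},
\[
\Theta_\omega F:=\omega^{-1}\Theta(\omega F)=\Theta F+\tfrac12(3\eta-1)F,\qquad
\Theta_\omega\zeta=\xi+(3\eta-1)\zeta .
\]
Consider
\[
\Xi=2wu-2w^2-\tfrac23w\bw+\tfrac19\bw^2+\tfrac12\zeta(3w^2+\bw^2).
\]
Using $\Theta\bw=\frac32(\bw-w)$, we compute
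\begin{align*}
\Theta_\omega(2wu)&=2w\Theta u+2u^2+(3\eta-1)wu,\\
\Theta_\omega(-2w^2)&=-4wu-(3\eta-1)w^2,\\
\Theta_\omega(-\tfrac23w\bw)&=-\tfrac23u\bw+w^2-(\tfrac23+\eta)w\bw,\\
\Theta_\omega(\tfrac19\bw^2)&=-\tfrac13w\bw+\tfrac1{18}(5+3\eta)\bw^2,\\
\Theta_\omega\big(\tfrac12\zeta(3w^2+\bw^2)\big)
&=\tfrac12\big(\xi+(3\eta-1)\zeta\big)(3w^2+\bw^2)+3\zeta wu+\tfrac32\zeta\bw(\bw-w).
\end{align*}
We add these lines and subtract $J$. The terms in $w\Theta u$, $wu$ and
$\zeta w\bw$ cancel, and we are left with
\begin{align*}
\Theta_\omega\Xi-J={}&2\big(u-\tfrac16\bw\big)^2+\xi\big(w^2+\tfrac12(w-\bw)^2\big)\\
&+\big(2-3\eta+\tfrac32\eta\zeta\big)w^2-(1+\eta)w\bw
+\big(\tfrac1{18}(4+3\eta)+\zeta(1+\tfrac32\eta)\big)\bw^2 .
\end{align*}
By \eqref{eq:cone}, the first line is nonnegative. The second one is at least
$pw^2-(1+\eta)w\bw+q\bw^2$, where
\[
p=\tfrac12(4-6\eta+3\eta^2)>0,\qquad q=\tfrac1{18}(1+3\eta)(4+9\eta).
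\]
For $\eta\in[0,1]$ we have
$(4-6\eta+3\eta^2)(1+3\eta)=4-3\eta(1-\eta)(3\eta-2)\ge3$. Hence
\[
4pq\ge\tfrac13(4+9\eta)\ge(1+\eta)^2 .
\]
The quadratic form is thus nonnegative, and $J\le\Theta_\omega\Xi$.

\smallskip
{\it Step 3.} It remains to estimate the effect of $\chi_L$. By
\eqref{eq:Dbounds} and Lemma \ref{lem:reg}-(ii), there is $c=c(T,\kappa)>0$ such
that
\begin{equation}\label{eq:two}
cx^{-3/2}\le D\le Ax^{-3/2}\qquad\text{for }x\ge1,\ t\le T .
\end{equation}
As $x\to0$, we have $w,u=O(x^{5/2})$, $\bw=O(x^{3/2})$, $\zeta=O(x)$ and
$\omega=O(x^{-1/2})$. As $x\to\infty$, the functions $w,u,\bw,\zeta,\omega$ are
all $O(x)$. We may thus integrate by parts with no boundary term:
\[
\int_0^\infty\omega\chi_LJ\frac{dx}x\le-\int_0^\infty\omega\,\Xi\,\Theta\chi_L\frac{dx}x .
\]
We integrate by parts once more in the term $2wu=\Theta(w^2)$ of $\Xi$. Since
$|\Theta\omega|\le\omega$ and
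$|\Theta\chi_L|+|\Theta^2\chi_L|\le C\chi_L\mathbf 1_{\{x\ge L\}}$, the last
expression is at most
\[
C\int_L^\infty\omega\chi_L(1+\zeta)(w^2+\bw^2)\frac{dx}x
\le C\int_L^\infty x^{-3/2}\,\frac{w^2+\bw^2}{D^2}\,\chi_L\frac{dx}{\sqrt x}.
\]
Here we used $D+P\le2x^{-1/2}$. The contribution of $w^2$ is at most
$CL^{-3/2}\cE$.

For $x\ge L$, $\chi_L$ is comparable to $(L/x)^6$. The Cauchy--Schwarz
inequality and \eqref{eq:two} give
\[
\bw(x)^2\le Cx^3\,\cE\int_x^\infty\frac{y^{-9/2}D(y)^2}{\chi_L(y)}\,dy
\le CL^{-6}x^{5/2}\,\cE .
\]
By \eqref{eq:two} again, the contribution of $\bw^2$ is at most
$C\cE\int_L^\infty x^{-5/2}dx\le CL^{-3/2}\cE$. Together with \eqref{eq:step1},
this ends the proof.
\end{proof}

\begin{prop}\label{prop:lip}
There is $C=C(T,A,\kappa)$ such that the following holds for all $1\le L<\infty$,
with $\Lambda_L=\exp(CL^{-3/2})$.

(i) Let $g\in\cC$ with $m_2(g)\le A$ and $D[g](1)\ge\kappa$. If $g^n\to g$ and
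$\tg^n\to g$ in $\cC$, then, uniformly in $t\in[0,T]$,
\[
\big\|W[S_tg^n]-W[S_t\tg^n]\big\|_L\le\big(\Lambda_L+o(1)\big)
\big\|W[g^n]-W[\tg^n]\big\|_{g,L}.
\]

(ii) If $g,\tg\in\cC$ satisfy \eqref{hyp}, then for all $t\in[0,T]$,
\[
\big\|W[S_tg]-W[S_t\tg]\big\|_L^2\le\Lambda_L^2\int_0^\infty
\Big(\frac{W[g]-W[\tg]}{D[g]\wedge D[\tg]}\Big)^2\chi_L\frac{dx}{\sqrt x}.
\]
\end{prop}

\begin{proof}
For any radial function $h$,
\[
|D[h](x)|\le(1\wedge x^{-3/2})\int(|v|^{-1}+|v|^2)\,|h|\,dv .
\]
So, by \eqref{eq:Dbounds}, the ratios $D[g^n]/D[g]$ and $D[\tg^n]/D[g]$ tend to
$1$ uniformly. For large $n$, the pair $g^n,\tg^n$ satisfies \eqref{hyp} with
$A+1$ and $\kappa/2$. By Lemma \ref{lem:reg}-(iv),
$\int_0^T\|S_tg^n-S_t\tg^n\|_\infty dt\to0$. Point (i) now follows from
Proposition \ref{prop:key}, the Gronwall lemma and the bound
$\|\cdot\|_L\le\|\cdot\|_{f,L}$.

For (ii), let $g^\lambda=(1-\lambda)g+\lambda\tg$ for $\lambda\in[0,1]$. By (i),
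the pointwise Lipschitz constant of $\lambda\mapsto W[S_tg^\lambda]$ in the norm
$\|\cdot\|_L$ is at most $\Lambda_L\|W[g]-W[\tg]\|_{g^\lambda,L}$. We conclude
since $D[g^\lambda]\ge D[g]\wedge D[\tg]$.
\end{proof}

\subsection{From regular to weak solutions}

Fix a smooth probability density $\rho$ supported in $[1,2]$, and put
$\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$ for $0<\eps\le1/2$. Let $f$ be a radial
probability measure with finite energy, and let $\mu$ be its image under
$v\mapsto|v|^2$. We denote by $f^\eps$ the radial function whose image is
$\mu*\rho_\eps$. For $R\ge1$ we set
$f^{\eps,R}(v)=\sigma(|v|^2/R)f^\eps(v)$, where $\sigma$ is a smooth cutoff with
$\mathbf 1_{[0,1]}\le\sigma\le\mathbf 1_{[0,2]}$.

The function $f^{\eps,R}$ is smooth and compactly supported. From
\eqref{def:WD},
\begin{equation}\label{eq:regdata}
m_2(f^{\eps,R})\le m_2(f)+1,\qquad D[f^{\eps,R}](1)\ge2^{-1/2}D[f](1)-R^{-1/2}.
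\end{equation}
Below, ``$\lim$'' means that first $R\to\infty$ and then $\eps\to0$. In this
limit $W[f^{\eps,R}]\to W[f]$ and $D[f^{\eps,R}]\to D[f]$ pointwise, and we always
have $0\le W[f^{\eps,R}]\le x$.

\begin{prop}\label{prop:ident}
Let $(f_t)_{t\in[0,T]}$ be a radial weak solution with $f_0\ne\delta_0$. For all
$t\in[0,T]$,
\[
\lim\big\|W[f_t]-W[S_tf_0^{\eps,R}]\big\|_1=0,
\]
where the limit in $R$ is understood as an upper limit.
\end{prop}

\begin{proof}
The energy is conserved, so $f_s\ne\delta_0$ for all $s$. By weak continuity,
$\min_{s\le T}D[f_s](1)>0$. By \eqref{eq:regdata}, for $R$ large, all the
functions $g_s=f_s^{\eps,R}$ satisfy the bounds of Proposition \ref{prop:lip},
with constants independent of $\eps$, $R$ and $s$. Let $\Lambda$ be the
corresponding value of $\Lambda_1$.

\smallskip
{\it Step 1.} We first establish an error formula, for fixed $\eps$ and $R$. The
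functions $g_s$ are supported in a fixed ball and bounded in $C^2$. They depend
continuously on $s$ in the uniform norm. Moreover
$W[g_s](x)=\int\psi_x(|v|^2)f_s(dv)$, where
\[
\psi_x(y)=\int(x-z)_+\,\sigma(z/R)\,\rho_\eps(z-y)\,dz
\]
is an admissible test function with $\|\psi_x''\|_\infty\le C_\eps x$. By Lemma
\ref{lem:radial}, $W[g_s](x)$ is $C^1$ in $s$. The residual
\[
r_s^{\eps,R}=\partial_sW[g_s]-Q[g_s]
\]
is continuous in $s$ and satisfies $|r_s^{\eps,R}(x)|\le C_\eps(1+x)$, with
$C_\eps$ independent of $R$.

Let $\Phi(s)=W[S_{t-s}g_s]$ for $s\in[0,t]$. For $s'<s''$ and $\delta=s''-s'$,
\[
\Phi(s'')-\Phi(s')=W[S_{t-s''}g_{s''}]-W[S_{t-s''}S_\delta g_{s'}].
\]
Let $s'$ and $s''$ tend to $s$. By Lemma \ref{lem:reg}-(iii), both $g_{s''}$ and
$S_\delta g_{s'}$ tend to $g_s$ in $\cC$. Furthermore
\[
\frac{W[g_{s''}]-W[S_\delta g_{s'}]}{\delta}
=\frac{W[g_{s''}]-W[g_{s'}]}{\delta}-\frac1\delta\int_0^\delta Q[S_\tau g_{s'}]\,d\tau
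\longrightarrow r_s^{\eps,R}.
\]
The convergence is pointwise and dominated by $C(1+x)$, so it holds in the norm
$\|\cdot\|_{g_s,1}$. By Proposition \ref{prop:lip}-(i), the pointwise Lipschitz
constant of $\Phi$ at $s$, in the norm $\|\cdot\|_1$, is at most
$\Lambda\|r_s^{\eps,R}\|_{g_s,1}$. This bound is continuous in $s$. Therefore
\begin{equation}\label{eq:error}
\big\|W[f_t^{\eps,R}]-W[S_tf_0^{\eps,R}]\big\|_1
\le\Lambda\int_0^T\|r_s^{\eps,R}\|_{f_s^{\eps,R},1}\,ds .
\end{equation}
For $R>x$ we have $\psi_x''(y)=\rho_\eps(x-y)$. By dominated convergence, as
$R\to\infty$ the integral in \eqref{eq:error} tends to
$\int_0^T\|r_s^\eps\|_{f_s^\eps,1}ds$, where
\[
r_s^\eps=Q[f_s]*\rho_\eps-Q[f_s^\eps].
\]

\smallskip
{\it Step 2.} We now estimate $r^\eps_s$, and omit the index $s$. We write
$M,U,D$ for the functions attached to $f$, and $U^\eps,D^\eps$ for those attached
to $f^\eps$. The residual vanishes for $x\le\eps$. Fix $x>\eps$, and let
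\[
I=[x-2\eps,x]\cap[0,\infty),\qquad\theta=\mu(I).
\]
Note that $z\vee\eps\ge x/3$ for $z\in I$. We have $r^\eps(x)=r_1-\frac32r_2$,
where
\begin{align*}
r_1&=\int\rho_\eps(x-y)\big[yD(y)-xD^\eps(x)\big]\mu(dy),\\
r_2&=\int_0^\infty\rho_\eps(x-y)M(y)\big[U(y)-U^\eps(x)\big]dy .
\end{align*}

Write $yD(y)=\int\beta(y,z)\mu(dz)$, with $\beta(y,z)=(y\wedge z)(y\vee z)^{-1/2}$.
For $y\in I$, $z\ge0$ and $\tau\in[\eps,2\eps]$,
\[
|\beta(y,z)-\beta(x,z+\tau)|\le C\eps\,(x\vee z)^{-1/2}.
\]
Indeed, if $x\vee z\ge4\eps$, this follows from
$|\nabla\beta(y,z)|\le C(y\vee z)^{-1/2}$. Otherwise both values of $\beta$ are at
most $C\sqrt\eps$. Since $\rho_\eps\le C/\eps$, we get
$|r_1|\le C\theta\,(x^{-1/2}+U(x))$.

Next, by Fubini's theorem,
\[
\int_0^\infty\rho_\eps(x-y)\,|U(y)-U(x)|\,dy
\le\int_I\Big(1\wedge\frac{Cz}\eps\Big)\frac{\mu(dz)}{\sqrt z}\le\frac{C\theta}{\sqrt x}.
\]
Separating the masses of $\mu$ on $I$ and on $(x,\infty)$, we also find that
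$|U^\eps(x)-U(x)|\le\theta x^{-1/2}+\eps U(x)/x$. Altogether,
\begin{equation}\label{eq:res}
|r^\eps(x)|\le C\Big[\frac\theta{\sqrt x}+\Big(\theta+\frac\eps x\Big)U(x)\Big].
\end{equation}

On the other hand, for $\tau\in[\eps,2\eps]$, we have $z+\tau\in[x/3,3x]$ if
$z\in I$, and $z+\tau\le3z$ if $z>x$. Hence
\begin{equation}\label{eq:low}
D^\eps(x)\ge\tfrac13\big(\theta x^{-1/2}+U(x)\big).
\end{equation}

\smallskip
{\it Step 3.} By \eqref{eq:res} and \eqref{eq:low}, $|r_s^\eps|/D[f_s^\eps]$ is
bounded by an absolute constant. If $x>0$ is not an atom of $\mu_s$, then
$\theta\to0$ as $\eps\to0$, while $D[f_s^\eps](x)\to D[f_s](x)>0$. The ratio thus
tends to $0$ almost everywhere. Since $\chi\,x^{-1/2}$ is integrable, we obtain
$\int_0^T\|r_s^\eps\|_{f_s^\eps,1}ds\to0$. Finally
$\lim\|W[f_t^{\eps,R}]-W[f_t]\|_1=0$ by dominated convergence, and the claim
follows from \eqref{eq:error}.
\end{proof}

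\begin{proof}[Proof of Theorem \ref{thm:main}]
Let first $L<\infty$. By \eqref{eq:regdata}, for $R$ large, $f_0^{\eps,R}$ and
$\tf_0^{\eps,R}$ satisfy \eqref{hyp} with $A+1$ and $\kappa/2$. We apply
Proposition \ref{prop:lip}-(ii) to them and pass to the limit. On the left we use
Proposition \ref{prop:ident} and the equivalence of $\|\cdot\|_L$ and
$\|\cdot\|_1$. On the right we use dominated convergence: by
\eqref{eq:Dbounds}, the integrand is at most
$C\kappa^{-2}x^{3/2}(1\vee x^3)\chi_L$. The case $L=\infty$ follows by monotone
convergence, since $\chi_L$ increases to $1$.
\end{proof}

\section{Applications}\label{sec:appli}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Corollary \ref{cor:wp}-(i)]
The energy is conserved by Lemma \ref{lem:radial}-(iv). If $f_0=\delta_0$, the
only solution is therefore $f_t=\delta_0$. Assume now that $f_0\ne\delta_0$.
Uniqueness follows from Theorem \ref{thm:main}, since $W[f_t]$ is continuous in
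$x$ and determines $f_t$.

For existence, consider $S_tf_0^{1/n,n}$ for large $n$. These solutions have
bounded energy, and their masses tend to $1$. By Lemma \ref{lem:radial}-(i) and
(ii), their integrals against a test function are uniformly Lipschitz in $t$.
Hence a subsequence converges weakly, for every $t\ge0$, to a weakly continuous
family of radial probability measures with bounded energy, starting from $f_0$.
By Lemma \ref{lem:radial}-(ii), the collision term is weakly continuous. So the
limit is a radial weak solution.
\end{proof}

\subsection{Stability}

We need to compare $\|\cdot\|_1$ with the Wasserstein distance.

\begin{lem}\label{lem:W1}
If $f,\tf$ are radial probability measures with energy at most $A$, then
$\cW_1(f,\tf)\le C_A\|W[f]-W[\tf]\|_1^{1/9}$.
\end{lem}

\begin{proof}
Let $w=W[f]-W[\tf]$ and $\delta=\|w\|_1$. Since $\cW_1(f,\tf)\le2\sqrt A$, we may
assume that $0<\delta\le1$. Coupling the radii monotonically and using a common
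direction, we get
\[
\cW_1(f,\tf)\le\int_0^\infty|M-\tilde M|\,\frac{dx}{2\sqrt x}.
\]
Let $h\in(0,1]$. The regions $x<h$ and $x>1/h$ contribute at most $(1+A)\sqrt h$,
because $|M-\tilde M|\le1\wedge(A/x)$. Next, $(W(x+h)-W(x))/h$ lies between
$M(x)$ and $M(x+h)$, so that
\[
|M-\tilde M|(x)\le\frac{|w(x)|+|w(x+h)|}h+(\mu+\tilde\mu)\big((x,x+h]\big).
\]
The last term contributes at most $2\sqrt h$. By the Cauchy--Schwarz inequality,
\[
\int_h^{1/h}\big(|w(x)|+|w(x+h)|\big)\frac{dx}{\sqrt x}
\le C\delta\Big(\int_h^{2/h}\frac{dx}{x^{3/2}\chi}\Big)^{1/2}\le C\delta h^{-11/4}.
\]
Thus $\cW_1(f,\tf)\le C_A(\sqrt h+\delta h^{-15/4})$. It remains to choose
$h=\delta^{2/9}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wp}-(ii) and (iii)]
Let $w_0=W[f_0]-W[\tf_0]$, and let $(V,\tilde V)$ be an optimal coupling of $f_0$
and $\tf_0$ for $\cW_2$. Then
\[
\delta:=\|w_0\|_\infty\le\mathbb E\big||V|^2-|\tilde V|^2\big|
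\le2\sqrt A\,\cW_2(f_0,\tf_0).
\]
By \eqref{eq:Dbounds}, Theorem \ref{thm:main} with $L=1$ gives
$\|W[f_t]-W[\tf_t]\|_1\le C\delta$ for $t\le T$. Lemma \ref{lem:W1} yields (ii).

For (iii), we may assume that $0<\delta\le1$. The masses and the energies are
equal, so
\[
w_0(x)=\int(|v|^2-x)_+\,(f_0-\tf_0)(dv),
\]
and thus $|w_0|\le\delta\wedge(Ax^{-2})$. We apply Theorem \ref{thm:main} with
$L=\infty$ and split the integral at $x=\delta^{-1/2}$. For all $t\ge0$,
\[
\|W[f_t]-W[\tf_t]\|_1^2\le\kappa^{-2}\int_0^\infty
\big(\delta\wedge(Ax^{-2})\big)^2(1\vee x^3)\frac{dx}{\sqrt x}
\le C(A,\kappa)\,\delta^{1/4}.
\]
We conclude again with Lemma \ref{lem:W1}.
\end{proof}

\end{document}
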